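\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}
\newcommand{\zb}{{\bar z}}

\begin{document}
\title{Morse index of minimal tori\\ in spheres of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Urbano characterized the Clifford torus in $\mathbb{S}^3$ by its Morse index, and Kusner and Wang did the same among minimal tori in $\mathbb{S}^4$. We prove this characterization among minimal tori in $\mathbb{S}^n$ for every $n$: the index is at least $n+2$, and only the Clifford torus has index $n+2$. The proof shows that in any codimension the Jacobi operator of a minimal torus has at least as many eigenvalues not exceeding $-2$ as the Laplace-Beltrami operator has eigenvalues not exceeding $2$.
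\end{abstract}

\section*{Introduction.}
Let $M$ be a closed connected oriented surface of genus $\gamma$ and let $\Phi\colon M\looparrowright\mathbb{S}^n\subset\mathbb{R}^{n+1}$ be a minimal immersion into the unit sphere. We write
$$
0=\lambda_0<\lambda_1\leqslant\lambda_2\leqslant\ldots
$$
for the spectrum of the Laplace-Beltrami operator $\Delta$ of the induced metric. By a theorem of Takahashi~\cite{Takahashi}, the components of $\Phi$ satisfy $\Delta f=2f$. The position of this known eigenvalue in the spectrum is described by the two numbers
$$
N(2)=\#\{i\,|\,\lambda_i<2\},\qquad m=\#\{i\,|\,\lambda_i=2\}.
$$
If $\mathbb{S}^d$ is the smallest great sphere containing $\Phi(M)$, then $m\geqslant d+1$.

The number $N(2)$ comes from the theory of extremal metrics. El Soufi and Ilias showed in the paper~\cite{ESI2} that the induced metric is extremal for the normalized eigenvalue with this number. Penskoi computed $N(2)$ for Otsuki tori in the paper~\cite{Penskoi}, and Karpukhin computed it for their bipolar surfaces in the paper~\cite{Karpukhin}. The tori with the least possible value $N(2)=1$ are classified.

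\begin{theorem}[El Soufi and Ilias,~\cite{ESI1}]\label{thESI}
A minimal immersion of a torus into $\mathbb{S}^n$ with $\lambda_1=2$ is congruent either to the Clifford torus in a great $\mathbb{S}^3$ or to the equilateral torus in a great $\mathbb{S}^5$.
\end{theorem}

Both surfaces are described in Section~\ref{examples}. Congruence is understood up to isometries of $\mathbb{S}^n$ and diffeomorphisms of $M$, so a multiple cover of a torus counts as a different immersion.

A second operator attached to $\Phi$ is the Jacobi operator $L$. It acts on sections of the normal bundle and gives the second variation of area,
$$
\int_M\langle Ls,s\rangle\,dv=\int_M\left(|\nabla s|^2-|A_s|^2-2|s|^2\right)dv,
$$
where $\nabla$ is the normal connection and $A_s$ is the shape operator. The number of negative eigenvalues of $L$ is the Morse index $\Ind(\Phi)$. This operator also has known eigensections. Simons proved in the paper~\cite{Simons} that the normal part $a^\perp$ of a constant vector $a\in\mathbb{R}^{n+1}$ satisfies $La^\perp=-2a^\perp$. It follows that $\Ind(\Phi)\geqslant n+1$ unless $\Phi$ is totally geodesic, see the paper~\cite{ElSoufi}.

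Urbano proved in the paper~\cite{Urbano} that a closed orientable minimal surface in $\mathbb{S}^3$ of index at most $5$ is a great sphere or the Clifford torus. This result is one of the ingredients in the proof of the Willmore conjecture by Marques and Neves~\cite{MarquesNeves}, which explains the interest in its analogues in higher codimension. Minimal two-spheres were treated by Ejiri in the paper~\cite{Ejiri}. For tori the best known result is the following one. It involves the holomorphic quartic differential $(\Phi_{zz}\cdot\Phi_{zz})\,dz^4$.

\begin{theorem}[Kusner and Wang,~\cite{KusnerWang}]\label{thKW}
A minimal torus in $\mathbb{S}^4$ has index at least $6$, with equality only for the Clifford torus. A minimal torus in $\mathbb{S}^n$ with vanishing quartic differential has index at least $n+3$, and the index of the equilateral torus in $\mathbb{S}^5\subset\mathbb{S}^n$ equals $n+3$.
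\end{theorem}

This leaves open whether the Clifford torus is the only minimal torus of least index in $\mathbb{S}^n$ for $n\geqslant5$. Our main theorem answers this question for all $n$. It also settles the case of equality in the second part of Theorem~\ref{thKW}.

\begin{theorem}\label{MainTheorem}
Let $\Phi$ be a minimal immersion of a torus into $\mathbb{S}^n$ and let $\mathbb{S}^d$ be the smallest great sphere containing its image. Then
\begin{equation}\label{main}
\Ind(\Phi)\geqslant(n-d+1)N(2)+m,
\end{equation}
and the inequality is strict if the quartic differential vanishes. Moreover,
\begin{itemize}
\item[1)] $\Ind(\Phi)\geqslant n+2$, with equality if and only if $\Phi$ is congruent to the Clifford torus;
\item[2)] if $\Phi$ is congruent neither to the Clifford torus nor to the equilateral torus, then $\Ind(\Phi)\geqslant 2n-d+3$;
\item[3)] if the quartic differential vanishes, then $\Ind(\Phi)=n+3$ if and only if $\Phi$ is congruent to the equilateral torus.
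\end{itemize}
\end{theorem}

In codimension one $L=\Delta-2-|A|^2$ is a scalar operator, and inequality~(\ref{main}) follows at once from $|A|^2\geqslant0$. Chen and Wang compared the two operators in this way for hypersurfaces in the paper~\cite{ChenWang}. In higher codimension $L$ acts on a curved bundle and no pointwise comparison is available.

As in the paper~\cite{Karpukhin}, the spectrum is counted by finding the place of the known eigenfunctions in it. Here the known eigensections are the fields $a^\perp$, so we study the numbers $J^-$ and $J$ of eigenvalues of $L$ in $(-\infty,-2)$ and $(-\infty,-2]$ respectively, counted with multiplicities. In the paper~\cite{Karpukhin} the place is found by separation of variables and Sturm's theorems. A general minimal torus has no symmetry, and we use instead an analogue of Picone's identity, on which Sturm's comparison theorem rests. It gives the following estimates in every genus.

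\begin{theorem}\label{counting}
Let $\Phi\colon M\looparrowright\mathbb{S}^n$ be a minimal immersion which is not totally geodesic. Then
\begin{align}
(n-3)(1-\gamma)&\leqslant J-N(2)-m\leqslant 4(\gamma-1)+h,\label{count1}\\
(n-3)(1-\gamma)-h&\leqslant J^--N(2)\leqslant 4(\gamma-1).\label{count2}
\end{align}
Here $h$ is the dimension of the space $\mathcal{H}$ of Definition~\ref{defH}, and $h=0$ if $n=3$. In particular, $J\geqslant N(2)+m$ for every minimal torus, and for a minimal torus in $\mathbb{S}^3$ one has $J^-=N(2)$ and $J=N(2)+m$.
\end{theorem}

For $\gamma\geqslant2$ and $n\geqslant4$ the lower bounds deteriorate, and we obtain no classification in that case.

Several tools of the proof come from earlier work. The complex form of the second variation is due to Micallef~\cite{Micallef}. Ejiri and Micallef~\cite{EjiriMicallef} compared the indices of area and energy by solving a Cauchy-Riemann equation and applying the Riemann-Roch theorem, and we count solutions in the same way. Savo~\cite{Savo} compared the Jacobi operator of a hypersurface with the Hodge Laplacian on $1$-forms by a different method.

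Section~\ref{forms} introduces two Hermitian forms, one on normal fields and one on tangent fields. In Section~\ref{proof} we compare them and prove Theorems~\ref{counting} and~\ref{MainTheorem}. Applications to polar surfaces and to the bipolar surfaces to Otsuki tori are given in Section~\ref{applications}.

\section{Hermitian forms on a minimal surface.}\label{forms}
From now on $\Phi$ is not totally geodesic. For a torus this is automatic, since a torus does not cover $\mathbb{S}^2$.

\subsection{Structure equations.}
We denote by $u\cdot v$ the complex bilinear product on $\mathbb{C}^{n+1}$ and put $|u|^2=u\cdot\bar u$. Let $z=x+iy$ be a local conformal coordinate and let $\rho|dz|^2$ be the induced metric, so that
$$
\Phi_z\cdot\Phi_z=0,\qquad|\Phi_z|^2=\frac{\rho}{2},\qquad dv=\rho\,dx\,dy.
$$
Let $\mathcal{N}$ be the complexified normal bundle of $M$ in $\mathbb{S}^n$. It has rank $n-2$, and its sections are regarded as maps to $\mathbb{C}^{n+1}$. The vectors $\Phi,\Phi_z,\Phi_\zb$ and the fibre of $\mathcal{N}$ are mutually orthogonal for the Hermitian product.

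Let $\Omega$ be the normal part of $\Phi_{zz}$. Since $\Phi$ is minimal, one has
\begin{equation}\label{structure}
\Phi_{zz}=\frac{\rho_z}{\rho}\Phi_z+\Omega,\qquad\Phi_{z\zb}=-\frac{\rho}{2}\Phi.
\end{equation}
For a section $s$ of $\mathcal{N}$, differentiation of $s\cdot\Phi=s\cdot\Phi_z=s\cdot\Phi_\zb=0$ gives
\begin{equation}\label{weingarten}
s_z=\nabla_zs-\frac{2}{\rho}(s\cdot\Omega)\Phi_\zb,\qquad
s_\zb=\nabla_\zb s-\frac{2}{\rho}(s\cdot\bar\Omega)\Phi_z.
\end{equation}
The normal part of the equality $\Phi_{zz\zb}=\Phi_{z\zb z}$ is the Codazzi equation $\nabla_\zb\Omega=0$. Thus $\Omega\,dz^2$ is a holomorphic quadratic differential with values in $\mathcal{N}$. It is not identically zero, hence its zeroes are isolated. The quartic differential from the introduction equals $(\Omega\cdot\Omega)\,dz^4$.

All integrations by parts below reduce to one formula. For smooth maps $F,G\colon M\to\mathbb{C}^{n+1}$ the form $\sum_k dF^k\wedge d\bar G^k$ is exact, and therefore
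\begin{equation}\label{stokes}
\int_MF_z\cdot\overline{G_z}\,dx\,dy=\int_MF_\zb\cdot\overline{G_\zb}\,dx\,dy.
\end{equation}
Here and below the integrands, taken together with $dx\,dy$, do not depend on the coordinate.

\subsection{The form on normal fields.}
For a smooth section $s$ of $\mathcal{N}$ let us put
$$
P(s)=\int_M\left(|\nabla s|^2-|A_s|^2\right)dv.
$$
This is the Hermitian form of the operator $L+2$. By the variational principle, $J$ is the maximal complex dimension of a space of smooth sections on which $P\leqslant0$. In the same way $J^-$ is the maximal dimension of a space on which $P$ is negative definite.

\begin{prop}\label{propP}
The following equalities hold,
$$
\frac14P(s)=\int_M\Bigl(|\nabla_zs|^2-\frac{2}{\rho}|s\cdot\bar\Omega|^2\Bigr)dx\,dy
=\int_M\Bigl(|\nabla_\zb s|^2-\frac{2}{\rho}|s\cdot\Omega|^2\Bigr)dx\,dy.
$$
\end{prop}
\begin{proof}
The normal and tangent parts of $ds$ are $\nabla s$ and $-A_s$. Hence formulae~(\ref{weingarten}) yield
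\begin{align*}
|\nabla s|^2\,dv&=2\left(|\nabla_zs|^2+|\nabla_\zb s|^2\right)dx\,dy,\\
|A_s|^2\,dv&=\frac{4}{\rho}\left(|s\cdot\Omega|^2+|s\cdot\bar\Omega|^2\right)dx\,dy.
\end{align*}
So $P(s)$ is twice the sum of the two integrals in the statement. Formula~(\ref{stokes}) with $F=G=s$ reads
$$
\int_M\Bigl(|\nabla_zs|^2+\frac{2}{\rho}|s\cdot\Omega|^2\Bigr)dx\,dy
=\int_M\Bigl(|\nabla_\zb s|^2+\frac{2}{\rho}|s\cdot\bar\Omega|^2\Bigr)dx\,dy,
$$
and this shows that the two integrals are equal.
\end{proof}

\begin{definition}\label{defH}
By $\mathcal{H}$ we denote the space of sections $s$ of $\mathcal{N}$ such that $\nabla_\zb s=0$ and $s\cdot\Omega=0$. We put $h=\dim_{\mathbb{C}}\mathcal{H}$.
\end{definition}

The conjugate space $\bar{\mathcal{H}}$ is given by the equations $\nabla_zs=0$ and $s\cdot\bar\Omega=0$. If $n=3$, then $\mathcal{N}$ is spanned by a real unit normal. In this case $s\cdot\Omega=0$ forces $s=0$ outside the zeroes of $\Omega$, so $h=0$.

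\subsection{The form on tangent fields.}
Let $\xi\,\partial_z$ be a smooth vector field of type $(1,0)$ on $M$. We denote it simply by $\xi$ and put
$$
R(\xi)=\int_M\Bigl(\frac{\rho}{2}|\xi_\zb|^2-|\xi|^2|\Omega|^2\Bigr)dx\,dy.
$$
The next proposition shows that the signature of $R$ is determined by the genus and the spectrum of $\Delta$.

\begin{prop}\label{propR}
The maximal dimension of a space of vector fields on which $R$ is negative definite equals $N(2)-1+\gamma$. The maximal dimension of a space on which $R\leqslant0$ equals $N(2)-1+\gamma+m$.
\end{prop}
\begin{proof}
Consider the map $X=\xi\Phi_z\colon M\to\mathbb{C}^{n+1}$ and put $\eta=\rho\xi$. By equations~(\ref{structure}),
\begin{equation}\label{dX}
X_z=\frac{\eta_z}{\rho}\Phi_z+\xi\Omega,\qquad X_\zb=\xi_\zb\Phi_z-\frac{\eta}{2}\Phi.
\end{equation}
Applying formula~(\ref{stokes}) with $F=G=X$ one obtains
\begin{equation}\label{Reta}
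R(\xi)=\int_M\Bigl(\frac{|\eta_z|^2}{2\rho}-\frac{|\eta|^2}{4}\Bigr)dx\,dy.
\end{equation}

The correspondence $\xi\mapsto\eta\,d\zb$ identifies vector fields of type $(1,0)$ with forms of type $(0,1)$. By the Hodge decomposition, $\eta=f_\zb+\eta^0$, where $f$ is a complex function with zero mean and $\eta^0\,d\zb$ is antiholomorphic, i.e. $\eta^0_z=0$. The antiholomorphic forms make up a space of dimension $\gamma$, and the two summands are orthogonal in $L^2$.

Let us expand $f=\sum_{i\geqslant1}c_if_i$ in orthonormal eigenfunctions of $\Delta$. One has
$$
\eta_z=f_{z\zb}=-\frac{\rho}{4}\Delta f,\qquad\int_M|f_\zb|^2\,dx\,dy=\frac14\sum_{i\geqslant1}\lambda_i|c_i|^2.
$$
Substitution into formula~(\ref{Reta}) gives
$$
R(\xi)=\frac{1}{32}\sum_{i\geqslant1}\lambda_i(\lambda_i-2)|c_i|^2-\frac14\int_M|\eta^0|^2\,dx\,dy.
$$
Among the indices $i\geqslant1$ there are $N(2)-1$ with $\lambda_i<2$ and $m$ with $\lambda_i=2$. Both statements follow.
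\end{proof}

\subsection{The Clifford torus and the equilateral torus.}\label{examples}
The Clifford torus is the image of the map
$$
\Phi(z)=\frac{1}{\sqrt2}\left(e^{ix},e^{iy}\right)\in\mathbb{C}^2=\mathbb{R}^4.
$$
The eigenvalues of $\Delta$ on it are $2(k^2+l^2)$, where $k,l\in\mathbb{Z}$, and $|A|^2=2$. If it lies in a great $\mathbb{S}^3\subset\mathbb{S}^n$, then $L$ is the direct sum of the operator $\Delta-4$ and of $n-3$ copies of $\Delta-2$. Its index is therefore $5+(n-3)=n+2$.

The equilateral torus is the image of the map
$$
\Phi(z)=\frac{1}{\sqrt3}\left(e^{i\re z},e^{i\re(\zeta z)},e^{i\re(\zeta^2z)}\right)\in\mathbb{C}^3=\mathbb{R}^6,\qquad\zeta=e^{2\pi i/3}.
$$
It lies in no great sphere smaller than $\mathbb{S}^5$. Its quartic differential vanishes, because $\Phi_{zz}\cdot\Phi_{zz}=(1+\zeta^4+\zeta^8)/48=0$.

\section{Proof of the Theorems}\label{proof}
\subsection{An identity of Picone type.}
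Let us decompose a constant vector $a$ into its parts along $\Phi$, $\Phi_z$, $\Phi_\zb$ and $\mathcal{N}$. Denote the second part by $\xi\Phi_z$ and the last one by $s=a^\perp$. Taking components of $a_z=a_\zb=0$ one finds that
\begin{equation}\label{system}
\nabla_zs+\xi\Omega=0,\qquad\xi_\zb-\frac{2}{\rho}\,s\cdot\bar\Omega=0.
\end{equation}
Thus the known eigenfunctions of $\Delta$ and the known eigensections of $L$ are linked by two equations of first order. For an arbitrary pair $(\xi,s)$, the failure of these equations measures the difference between our two forms.

\begin{prop}\label{Picone}
For every vector field $\xi$ of type $(1,0)$ and every section $s$ of $\mathcal{N}$ one has
$$
\frac14P(s)-R(\xi)=\int_M|\nabla_zs+\xi\Omega|^2\,dx\,dy-\int_M\frac{\rho}{2}\Bigl|\xi_\zb-\frac{2}{\rho}\,s\cdot\bar\Omega\Bigr|^2dx\,dy.
$$
\end{prop}
\begin{proof}
We apply formula~(\ref{stokes}) with $F=\xi\Phi_z$ and $G=s$. In view of formulae~(\ref{weingarten}) and~(\ref{dX}) it becomes
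\begin{equation}\label{pairing}
\int_M\xi\Omega\cdot\overline{\nabla_zs}\,dx\,dy=-\int_M\xi_\zb\,\overline{(s\cdot\bar\Omega)}\,dx\,dy.
\end{equation}
Let us expand the squares on the right hand side of the required identity. The terms containing only $s$ give $\frac14P(s)$ by Proposition~\ref{propP}. The terms containing only $\xi$ give $-R(\xi)$. The mixed terms give
$$
2\re\int_M\left(\xi\Omega\cdot\overline{\nabla_zs}+\xi_\zb\,\overline{(s\cdot\bar\Omega)}\right)dx\,dy,
$$
which is zero by formula~(\ref{pairing}).
\end{proof}

\begin{corollary}\label{comparison}
If the first equation in~(\ref{system}) holds, then $P(s)\leqslant4R(\xi)$. If the second one holds, then $4R(\xi)\leqslant P(s)$.
\end{corollary}

We shall solve the first equation for $s$ and the second one for $\xi$. To count the solutions we use the following remark. Let $D$ be an elliptic operator on $M$ and let $B$ be a linear map from a finite-dimensional space $W$ to the space of smooth sections in which $D$ takes values. Then
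\begin{equation}\label{fredholm}
\dim\{(w,u)\,|\,w\in W,\ Du+Bw=0\}\geqslant\dim W+\operatorname{index}D.
\end{equation}
Indeed, the equation is solvable for $w$ in a subspace of codimension at most $\dim\operatorname{coker}D$, and $u$ is determined up to $\ker D$.

\subsection{Lower estimates for $J$ and $J^-$.}\label{lower}
The operator $s\mapsto\nabla_zs\,dz$ is the complex conjugate of the Cauchy-Riemann operator $s\mapsto\nabla_\zb s\,d\zb$ on $\mathcal{N}$. The bundle $\mathcal{N}$ is the complexification of a real bundle, so its degree is zero. By the Riemann-Roch theorem both operators have index $(n-2)(1-\gamma)$.

For a finite-dimensional space $W$ of vector fields let us put
$$
U(W)=\{s\,|\,\nabla_zs+\xi\Omega=0\text{ for some }\xi\in W\}.
$$
Since the zeroes of $\Omega$ are isolated, the field $\xi$ is determined by $s$. Hence inequality~(\ref{fredholm}) gives
\begin{equation}\label{dimU}
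\dim U(W)\geqslant\dim W+(n-2)(1-\gamma).
\end{equation}

By Proposition~\ref{propR} we can take $W$ of dimension $N(2)-1+\gamma+m$ with $R\leqslant0$ on $W$. Then $P\leqslant0$ on $U(W)$ by Corollary~\ref{comparison}. Therefore,
$$
J\geqslant\dim U(W)\geqslant N(2)+m+(n-3)(1-\gamma).
$$
This is the lower estimate in~(\ref{count1}).

Now let us take $W$ of dimension $N(2)-1+\gamma$ with $R$ negative definite on $W$. Again $P\leqslant0$ on $U(W)$. Suppose that $s\in U(W)$ and $P(s)=0$. Then the corresponding field $\xi$ is zero by Corollary~\ref{comparison}, so $\nabla_zs=0$. Proposition~\ref{propP} then gives $s\cdot\bar\Omega=0$, i.e. $s\in\bar{\mathcal{H}}$. Thus $P$ is negative definite on any complement of $U(W)\cap\bar{\mathcal{H}}$ in $U(W)$. Together with inequality~(\ref{dimU}) this proves the lower estimate in~(\ref{count2}).

\subsection{Upper estimates for $J$ and $J^-$.}
The Cauchy-Riemann operator $\xi\mapsto\xi_\zb$ on vector fields has index $3-3\gamma$. For a finite-dimensional space $V$ of sections of $\mathcal{N}$, let $Z$ be the space of pairs $(s,\xi)$ with $s\in V$ which satisfy the second equation in~(\ref{system}). By inequality~(\ref{fredholm}),
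$$
\dim Z\geqslant\dim V+3-3\gamma.
$$

First let $\dim V=J$ and $P\leqslant0$ on $V$. By Corollary~\ref{comparison}, $R\leqslant0$ on the image of the projection $(s,\xi)\mapsto\xi$. If $(s,0)\in Z$, then $s\cdot\bar\Omega=0$. Proposition~\ref{propP} and the inequality $P(s)\leqslant0$ then imply $\nabla_zs=0$. So the kernel of the projection has dimension at most $h$, and Proposition~\ref{propR} yields
$$
N(2)-1+\gamma+m\geqslant J+3-3\gamma-h.
$$
This is the upper estimate in~(\ref{count1}).

Next let $\dim V=J^-$ and let $P$ be negative definite on $V$. Consider a non-zero pair $(s,\xi)\in Z$. If $s\ne0$, then $4R(\xi)\leqslant P(s)<0$. If $s=0$, then $\xi_\zb=0$ and $\xi\ne0$, so $R(\xi)<0$ by the definition of $R$. Hence the projection is injective on $Z$ and $R$ is negative definite on its image. Proposition~\ref{propR} gives
$$
N(2)-1+\gamma\geqslant J^-+3-3\gamma.
$$
This is the upper estimate in~(\ref{count2}), and Theorem~\ref{counting} is proved.

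\subsection{Proof of Theorem~\ref{MainTheorem}.}
Let $M$ be a torus. We need one more estimate, whose proof is postponed to Section~\ref{isotropicproof}.

\begin{prop}\label{isotropic}
If $M$ is a torus and $\Omega\cdot\Omega\equiv0$, then $J\geqslant N(2)+m+1$.
\end{prop}

Let $\Phi'$ be the map $\Phi$ regarded as an immersion into $\mathbb{S}^d$. The normal bundle of $\Phi$ is the orthogonal sum of the normal bundle of $\Phi'$ and of $n-d$ line bundles spanned by constant vectors. On each of these line bundles the shape operator vanishes and $L=\Delta-2$. Consequently,
$$
\Ind(\Phi)=\Ind(\Phi')+(n-d)N(2).
$$
Theorem~\ref{counting} applied to $\Phi'$ gives $\Ind(\Phi')\geqslant N(2)+m$, and inequality~(\ref{main}) follows. If the quartic differential vanishes, then Proposition~\ref{isotropic} applied to $\Phi'$ shows that the inequality is strict. It remains to prove statements 1)--3). Recall that $m\geqslant d+1$.

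Suppose that $\Phi$ is congruent neither to the Clifford torus nor to the equilateral torus. Then $N(2)\geqslant2$ by Theorem~\ref{thESI}, and one obtains
$$
\Ind(\Phi)\geqslant2(n-d+1)+d+1=2n-d+3\geqslant n+3.
$$
This proves statement 2). If in addition the quartic differential vanishes, then the first inequality is strict and $\Ind(\Phi)\geqslant n+4$.

For the equilateral torus $d=5$ and the quartic differential vanishes. The strict form of inequality~(\ref{main}) gives $\Ind(\Phi)>(n-4)+6=n+2$. The Clifford torus has index $n+2$ by Section~\ref{examples}. This proves statement 1).

Finally, the index of the equilateral torus is exactly $n+3$ by Theorem~\ref{thKW}. The Clifford torus has index $n+2$, and we have seen that any other torus with vanishing quartic differential has index at least $n+4$. This proves statement 3).

\subsection{Polar and bipolar surfaces.}\label{applications}
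Let $\Phi$ be a minimal torus in $\mathbb{S}^3$ with unit normal $\nu$. In a flat coordinate $\Omega$ is a non-zero constant multiple of $\nu$, so $|A|$ does not vanish. Lawson showed in the paper~\cite{Lawson} that $\nu\colon M\looparrowright\mathbb{S}^3$ is again a minimal immersion, called the polar torus. Its induced metric is that of $\Phi$ multiplied by $\frac12|A|^2$.

\begin{corollary}
A minimal torus in $\mathbb{S}^3$ and its polar torus have the same numbers $N(2)$ and $m$.
\end{corollary}
\begin{proof}
The Dirichlet integral is conformally invariant. Therefore
$$
P(f\nu)=\int_M\left(|\nabla f|^2-|A|^2|f|^2\right)dv
$$
is the Hermitian form of the operator $\Delta-2$ of the polar torus. So the numbers $N(2)$ and $m$ of the polar torus equal $J^-$ and $J-J^-$, and Theorem~\ref{counting} applies.
\end{proof}

Inequality~(\ref{main}) turns every computation of $N(2)$ for a torus into a bound for its Morse index. Consider the bipolar surfaces $\tilde O_{\frac pq}\subset\mathbb{S}^4$ to Otsuki tori, where $p,q$ are coprime and $\frac12<\frac pq<\frac{\sqrt2}{2}$. Karpukhin proved in the paper~\cite{Karpukhin} that they are tori, with $N(2)=2q+4p-2$ for odd $q$ and $N(2)=q+2p-2$ for even $q$. His parametrization shows that the five coordinate functions are linearly independent, so $m\geqslant5$.

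\begin{corollary}
The index of $\tilde O_{\frac pq}$ is at least $2q+4p+3$ if $q$ is odd, and at least $q+2p+3$ if $q$ is even.
\end{corollary}

These bounds hold for all admissible $\frac pq$. Morozov obtained finer estimates in the paper~\cite{Morozov} for $\frac pq$ close to $\frac{\sqrt2}{2}$.

\subsection{Proof of Proposition~\ref{isotropic}.}\label{isotropicproof}
Let us use a flat coordinate $z$ on the torus. Then $\Omega$ is a global section of $\mathcal{N}$, and vector fields $\xi$ are doubly periodic functions. Polarizing the second formula of Proposition~\ref{propP} one has
$$
\frac14P(s,\Omega)=\int_M\Bigl(\nabla_\zb s\cdot\overline{\nabla_\zb\Omega}-\frac{2}{\rho}(s\cdot\Omega)\overline{(\Omega\cdot\Omega)}\Bigr)dx\,dy=0
$$
for every section $s$.

Let $W$ be a space of dimension $N(2)+m$ on which $R\leqslant0$. By Section~\ref{lower}, $\dim U(W)\geqslant N(2)+m$ and $P\leqslant0$ on $U(W)$. Hence $P\leqslant0$ on $U(W)+\mathbb{C}\,\Omega$, and it is enough to show that $\Omega\notin U(W)$.

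Assume that $\nabla_z\Omega+\xi\Omega=0$ for some $\xi\in W$. Proposition~\ref{Picone} with $s=\Omega$ gives
$$
\int_M\frac{\rho}{2}\Bigl|\xi_\zb-\frac{2}{\rho}|\Omega|^2\Bigr|^2dx\,dy=R(\xi)\leqslant0,
$$
so $\xi_\zb=2|\Omega|^2/\rho$. The integral of the left hand side over the torus is zero, while the integral of the right hand side is positive. This contradiction completes the proof.

\end{document}
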